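\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{theorem}{section}
\numberwithin{claim}{section}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\numberwithin{proposition}{section}
\def\R{\mathbb{R}}
\def\cD{\mathcal{D}}
\def\cR{\mathcal{R}}
\def\cK{\mathcal{K}}
\def\cJ{\mathcal{J}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\bc{\mathbf{c}}

\begin{document}

\title{Two soliton collision with arbitrary speeds\\ and creation of solitons for the BBM equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the collision of two solitons for the nonintegrable BBM equation
\[
(1-\partial_x^2)\partial_t u+\partial_x(u+u^2)=0 .
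\]
For this equation, as for the quartic gKdV equation, the outcome of a collision is known when one soliton is very small or when the two speeds are very close. Here the incoming speeds $c_1^->c_2^->1$ are arbitrary.

First, we prove that both solitons always survive, with outgoing speeds $c_1^+\ge c_1^-$ and $1<c_2^+\le c_2^-$. Unless the collision is perfectly elastic, these inequalities are strict and \emph{at least one new soliton is created}.

Second, we prove the general law behind this creation. Every nonzero localized solution with $\int u\ge0$ emits a soliton. Moreover, if a localized solution emits finitely many solitons with distinct speeds, then the sum of their integrals is at least $\int u$. For the KdV equation, such statements come from inverse scattering. In the present case, they follow from an exact monotonicity formula, valid for solutions of any size.
\end{abstract}

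\section{Introduction}

This paper deals with the Benjamin--Bona--Mahony (BBM) equation
\begin{equation}\label{bbm}
(1-\partial_x^2)\partial_t u+\partial_x(u+u^2)=0,\qquad t,x\in\R,
\end{equation}
a model for long water waves introduced in \cite{Pe}, \cite{BBM}. It is an ordinary differential equation in $H^1(\R)$. Its solutions are global, and they preserve
\begin{equation}\label{cons}
E(u)=\int (u^2+u_x^2),\qquad H(u)=\int\Big(\frac{u^2}2+\frac{u^3}3\Big),\qquad I(u)=\int u ,
\end{equation}
the last one if $u(0)\in L^1$. We call $E$ the energy and $I$ the \emph{volume}. There is no other local conservation law (Olver \cite{Ol}). For $c>1$, set
\begin{equation}\label{defQ}
k=k(c)=\sqrt{1-\frac1c},\qquad Q_c(x)=\frac{3(c-1)}{2\cosh^2(kx/2)},\qquad\text{so that}\quad c\,(Q_c-Q_c'')=Q_c+Q_c^2 .
\end{equation}
By \emph{soliton}, we always mean a solution $Q_c(x-ct-x_0)$ with $c>1$.

\subsection{Known results on solitons and their collisions}

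\noindent\emph{a. The integrable case.}
For the KdV equation, collisions are elastic, and a smooth decaying solution splits into solitons on the right half-line (Eckhaus and Schuur \cite{ES}). These solitons correspond to the bound states of a Schr\"odinger operator. Hence, nonzero data with nonnegative integral produce at least one soliton (Simon \cite{Si}). By the first trace formula of Zakharov and Faddeev \cite{ZF}, the total volume of the solitons is at least the volume of the data. For the Benjamin--Ono equation, which is also integrable, the decomposition was recently proved by Gassot, G\'erard and Miller \cite{GGM}.

\medskip
\noindent\emph{b. PDE results for the BBM equation.}
The solitons are stable in $H^1$ (Weinstein \cite{We}). Their asymptotic stability is due to Miller and Weinstein \cite{MW}, El Dika \cite{ED}, Mizumachi \cite{Mi1} and Martel \cite{Ma}; see Cuccagna, Del Santo and Maeda \cite{CDM} for general powers. We will use the following result.

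\medskip
\noindent\textbf{Ingoing $2$-soliton solutions (El Dika and Martel \cite{EM}).}
\emph{Given $c_1^->c_2^->1$ and $x_1^-,x_2^-\in\R$, there is a unique $H^1$ solution $u$ of \eqref{bbm} such that, for some $C,\beta>0$ and all $t\le0$,}
\begin{equation}\label{ingoing}
\Big\|u(t)-\sum_{j=1,2}Q_{c_j^-}(\cdot-c_j^-t-x_j^-)\Big\|_{H^1}\le Ce^{\beta t}.
\end{equation}

\noindent\emph{c. Collisions for nonintegrable equations.}
Martel and Merle \cite{MM1} gave the first description of such a collision, for the quartic gKdV equation with one very small soliton. They showed that both solitons survive, that the fast one gains speed while the slow one loses speed, and that a nonzero residue is left. They treated nearly equal speeds in \cite{MM2}, and Mu\~noz \cite{Mu} considered other nonlinearities. For \eqref{bbm}, the collision was described, and shown to be inelastic, by Martel, Merle and Mizumachi \cite{MMM} for $c_2^-$ close to $1$, and by Martel and Merle \cite{MM3} for $c_2^-$ close to $c_1^-$.

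Beyond these regimes, pure $2$-solitons of the quartic gKdV equation were excluded in \cite{MM4} for an explicit range of speeds, and by Liu and Yang \cite{LY} for all speeds. These proofs go by contradiction and do not tell what comes out of the collision.

\subsection{Motivation of the problem}

The question raised in \cite{MM1} is to determine the behavior of the solution after the collision. The descriptions just recalled rely on an approximate solution expanded in a small parameter. For general speeds, there is no such parameter, and the conservation laws do not keep the solution close to a sum of solitons. A priori, the slow soliton could be destroyed, or the two waves could merge into a localized object which is not a soliton. Numerical studies, for example by Bona, Pritchard and Scott \cite{BPS}, suggest that neither happens. Our purpose is to prove this for \eqref{bbm}, and to find what an inelastic collision leaves behind.

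\subsection{Main results}

To state the results, we first need to define the outgoing solitons of a solution.

\begin{proposition}[Outgoing solitons]\label{DEC}
Let $u$ be an $H^1$ solution of \eqref{bbm}. There exist $N\in\{0,1,\dots,\infty\}$, $N$ speeds $c_1^+\ge c_2^+\ge\dots>1$, and $C^1$ functions $X_j$ with $\dot X_j\to c_j^+$ and $X_j-X_{j+1}\to+\infty$, such that the following holds. For every finite $n\le N$ and every $\sigma>c_{n+1}^+$,
\begin{equation}\label{dec}
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j=1}^nQ_{c_j^+}(\cdot-X_j(t))\Big\|_{H^1(x>\sigma t)}=0 .
\end{equation}
Here $c_{N+1}^+=1$ if $N<\infty$, and $c_j^+\to1$ as $j\to\infty$ if $N=\infty$.
\end{proposition}

Our first main result describes the outcome of the collision, with no restriction on the speeds.

\begin{theorem}[Collision of two solitons with arbitrary speeds]\label{COL}
Let $c_1^->c_2^->1$, and let $u$ be the solution of \eqref{bbm} satisfying \eqref{ingoing}. Then $N\ge2$, and exactly one of the following holds.
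\begin{enumerate}
\item[\rm(a)] Perfectly elastic collision: $N=2$, and for some $x_1^+,x_2^+\in\R$,
\[
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j=1,2}Q_{c_j^-}(\cdot-c_j^-t-x_j^+)\Big\|_{H^1(\R)}=0 .
\]
\item[\rm(b)] Creation of a soliton: $N\ge3$ and
\[
c_1^+>c_1^->c_2^->c_2^+\ge c_3^+>1 .
\]
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark 1.}
Thus the collision never ends with exactly two solitons and a nonzero residue. By \cite{MMM} and \cite{MM3}, case (a) does not occur when $c_2^-$ is close to $1$ or to $c_1^-$. Therefore the residues found in these works contain a third soliton. We do not prove here that (a) is impossible for the remaining speeds.

\medskip
The survival of the slow soliton and the creation of a new one both come from the following property of general solutions.

\begin{theorem}[Volume of the outgoing solitons]\label{VOL}
Let $u_0\in H^1\cap L^1$ be such that $e^{ax}u_0\in H^1$ for some $a>0$, and let $u$ be the solution of \eqref{bbm} with $u(0)=u_0$.
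\begin{enumerate}
\item[\rm(i)] If $u_0\ne0$ and $\int u_0\ge0$, then $N\ge1$.
\item[\rm(ii)] If $N<\infty$ and the speeds $c_j^+$ are distinct, then each $X_j(t)-c_j^+t$ converges exponentially fast, and
\begin{equation}\label{trace}
\sum_{j=1}^N\int Q_{c_j^+}=6\sum_{j=1}^N\sqrt{c_j^+(c_j^+-1)}\ \ge\ \int u_0 .
\end{equation}
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark 2.}
1. Theorem \ref{VOL} extends to a nonintegrable equation the two spectral properties of KdV recalled above. The data may be large or small.

2. The proofs rest on the identity of Proposition \ref{MONO}, which uses the quadratic nonlinearity and the form of $Q_c$. We do not obtain the analogue of Theorem \ref{COL} for the quartic gKdV equation. We also leave open the finiteness of $N$ and the behavior of $u$ for $x<t$.

3. Several ingredients come from earlier work. Monotonicity of the localized energy was introduced by Martel and Merle for gKdV (see \cite{MM0}) and adapted to \eqref{bbm} in \cite{ED}, \cite{Mi1}. Exponential weights are due to Pego and Weinstein \cite{PW}. Removing a small exact solution, in order to use such weights for $H^1$ data, is an idea of Mizumachi \cite{Mi2}. Weighted volumes were combined with the sign of the nonlinearity by Mu\~noz and Ponce \cite{MP}. The comparison of incoming and outgoing speeds through two conservation laws follows \cite{MM1}, where $\int u$ is also used to study the residue.

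\medskip
The plan is the following. In Section 2, we construct the monotone functional. In Section 3, we use it to extract the solitons one at a time. In Section 4, we let its speed parameter tend to $1$ and show that what remains has nonpositive volume. The theorems are proved in Section 5. Throughout, $C$, $\theta$ and $\beta$ are positive constants which may change from line to line.

\section{Construction of a monotone functional}

\subsection{Notation and localized energy}

Let $\cR=(1-\partial_x^2)^{-1}$, which is the convolution with $\frac12e^{-|x|}$, and let $\cD=\partial_x\cR$. Set
\[
e(f,g)=fg+f_xg_x,\qquad e(f)=e(f,f),\qquad (f,g)=\int e(f,g),
\]
so that $(f,\cD g)=-\int f_xg$. For $0<k<1$, set
\[
|f|_k^2=\int e^{kx}f^2,\qquad \|f\|_k^2=\int e^{kx}e(f),\qquad H^1_k=\{f\in H^1:\ \|f\|_k<\infty\}.
\]
If $F(x)=\int_x^{+\infty}f$, the Young, Cauchy--Schwarz and Sobolev inequalities give
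\begin{equation}\label{hardy}
|F|_k\le\frac2k|f|_k,\qquad ke^{kx}F^2\le|f|_k^2,\qquad e^{kx}f^2\le C\|f\|_k^2,\qquad |F^2|_k\le\frac4{k^{3/2}}\|f\|_{L^2}|f|_k .
\end{equation}
The last estimate follows from the first two, since $F^2=\int_x^{+\infty}2Ff$.

We will work with $C^1$ solutions, with values in $H^1$, of the forced equation
\begin{equation}\label{F}
\partial_tu=-\cD(u+u^2)+G .
\end{equation}
Equation \eqref{bbm} is the case $G=0$. By direct computation,
\begin{equation}\label{local}
\partial_te(u)+\partial_x\Phi(u)=2e(u,G),\qquad\Phi(u)=2u\,\cR(u+u^2)-u^2-\tfrac23u^3 .
\end{equation}

\begin{lemma}[Energy flux]\label{FLUX}
Let $0<\nu<1$, and let $\omega>0$ satisfy $|\omega'|\le\nu\omega$. Then $\cR$ and $\cD$ are bounded from $L^2(\omega\,dx)$ to $H^1(\omega\,dx)$, and $\int\omega|\Phi(u)|\le C(1+\|u\|_{L^\infty})\int\omega u^2$. If also $\omega''\le\nu^2\omega$, then
\begin{equation}\label{flux}
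\int\omega\,\Phi(u)\le s(\nu)\int\omega u^2+C\int\omega|u|^3,\qquad s(\nu)=\frac{2+\nu^2}{2-\nu^2}.
\end{equation}
All the constants are absolute. Moreover, $s(k(c))<c$ for all $c>1$.
\end{lemma}

\noindent\emph{Proof.}
Since $\omega(x)\le e^{|x-x'|}\omega(x')$, Young's inequality shows that $\cR$ and $\cD$ are bounded on $L^2(\omega\,dx)$ and on $L^{3/2}(\omega\,dx)$. With $\partial_x\cD=\cR-1$, this gives the first statements and the bound on the cubic terms of $\Phi$. For $g=\cR u$,
\[
\int\omega ug=\int\omega\,e(g)-\frac12\int\omega''g^2\ge\Big(1-\frac{\nu^2}2\Big)\int\omega g^2 .
\]
By Cauchy--Schwarz, $\int\omega ug\le(1-\frac{\nu^2}2)^{-1}\int\omega u^2$, and \eqref{flux} follows. Finally, $c=1/(1-k^2)$ and $(2+k^2)(1-k^2)<2-k^2$. \hfill$\Box$

\medskip
The lemma applies to $\omega=e^{\nu x}$ and to $\omega=\psi_\nu'$, where $\psi_\nu(x)=(1+e^{-\nu x})^{-1}$. Note that $\psi_\nu'$ is comparable to $e^{-\nu|x|}$. Seen as a linear equation with the bounded coefficient $1+u$, \eqref{F} preserves $H^1_k$ if $G$ is continuous in $H^1_k$. For $G=0$, using the weights $e^{kx}$ and $\psi_{1/2}(\pm x-\Lambda-Ct)$ with $\Lambda$ large, we obtain, for some $C=C(E(u))$,
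\begin{equation}\label{finite}
\|u(t)\|_k\le e^{Ck|t|}\|u(0)\|_k,\qquad\lim_{t\to+\infty}\|u(t)\|_{H^1(|x|>Ct)}=0 .
\end{equation}
Define the \emph{front speed} of a function $u(t,x)$ by
\[
\bc(u)=\inf\big\{\sigma\ge1:\ \|u(t)\|_{H^1(x>\sigma t)}\to0\text{ as }t\to+\infty\big\}.
\]

\begin{claim}\label{AHEAD}
Let $u$ be a solution of \eqref{F}, bounded in $H^1$, and let $c>\bc(u)$, $k=k(c)$. If $u$ is $C^1$ in $H^1_k$ and $e^{-kct}\|G\|_k^2\to0$, then $P(t)=e^{-kct}\|u(t)\|_k^2\to0$ as $t\to+\infty$.
\end{claim}

Indeed, we use \eqref{local}--\eqref{flux} and split the cubic term at $x=\sigma t$, where $\bc(u)<\sigma<c$. This gives $\dot P\le-k\,(c-s(k)-o(1))P+o(1)$.

\subsection{The monotonicity formula}

For $c>1$, $k=k(c)$ and $u\in H^1_k$, let $U(x)=\int_x^{+\infty}u$ and
\begin{equation}\label{defK}
\cK_c(u)=\int e^{kx}\Big(\frac k{9c}U^3+kUu^2-\frac13u^3-cu^2-\frac c2u_x^2\Big)dx .
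\end{equation}
By \eqref{hardy}, $\cK_c$ is a continuous polynomial on $H^1_k$, and $|\cK_c(u)|\le C_k(1+\|u\|_{H^1})\|u\|_k^2$. With $\Gamma=\int_x^{+\infty}g$, its differential is
\begin{equation}\label{DK}
D\cK_c(u)g=\int e^{kx}\Big[\Big(\frac k{3c}U^2+ku^2\Big)\Gamma+(2kUu-u^2-2cu)g-cu_xg_x\Big].
\end{equation}
We also introduce two functions which vanish when $u$ is a translate of $Q_c$:
\begin{equation}\label{etaV}
\eta=u-kU+\frac{U^2}{6c},\qquad V=\cR(u+u^2)-cu .
\end{equation}

\begin{proposition}[Monotonicity formula]\label{MONO}
For all $u\in H^1_k$,
\begin{equation}\label{mono}
D\cK_c(u)\big[-\cD(u+u^2)\big]-kc\,\cK_c(u)=\cJ_c(u),
\end{equation}
where
\[
\cJ_c(u)=\frac{kc^2}3|\eta_x|_k^2+\frac{k(4-k^2)}8|V|_k^2+\frac k6\Big|4c\eta_x+3V_x+\frac32kV\Big|_k^2 .
\]
In particular, for any solution of \eqref{bbm} in $H^1_k$, $\frac d{dt}\big(e^{-kct}\cK_c(u)\big)=e^{-kct}\cJ_c(u)\ge0$.
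\end{proposition}

\noindent\emph{Proof.} \emph{Step 1. Scaling.}
By density, we take $u\in C_c^\infty$. Since $D\cK_c(u)u_x=-k\cK_c(u)$, the left-hand side of \eqref{mono} is $D\cK_c(u)[-V_x]$. Write $u(x)=ck^2\tilde u(kx)$, $V(x)=c^2k^4v(kx)$ and $\mu=k^2$, and drop the tilde. Let $\langle f,g\rangle=\int e^xfg$, with norm $|\cdot|$. For this product, the adjoint of $p=-\partial_x$ is $q=1-p$. In the new variables,
\[
u=pU,\qquad S:=\tfrac16U^2,\qquad\eta:=S-qU,\qquad\xi:=p^2u-u+u^2=(1-\mu p^2)v,
\]
and the functional is $c^3k^3\int e^x\big(\frac{1-\mu}9U^3+\mu Uu^2-\frac\mu3u^3-u^2-\frac\mu2(pu)^2\big)$. Hence the left-hand side of \eqref{mono} equals $c^4k^6\langle\Psi,v\rangle$, where
\[
\Psi=2(1-\mu)S+6\mu pqS+\mu p(u^2)-2qu-\mu pq^2u
\]
is the gradient of this integral with respect to $U$.

\smallskip
\emph{Step 2. Two identities.} Let $\phi=2S-2qu=2\eta+2q^2U$. First,
\begin{equation}\label{id1}
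\Psi=(1-\mu q^2)\phi+2\mu(1-2p)p\eta+\mu p\xi .
\end{equation}
Indeed, insert $S=\eta+qU$ and $u^2=\xi+pq(1+p)U$ in $\Psi$. On both sides of \eqref{id1}, the operator acting on $\eta$ is $2-2\mu+6\mu pq$, the one acting on $\xi$ is $\mu p$, and the one acting on $U$ is $2q^2-2\mu q^4$.

Second,
\begin{equation}\label{id2}
\langle\phi,\xi\rangle=3|p\eta|^2 .
\end{equation}
To check this, set $A=\int e^xUu^2$ and $B=\int e^xu^3$. Integrating by parts, we have
\[
\langle pf,f\rangle=\tfrac12|f|^2,\qquad\langle pu,Uu\rangle=\tfrac12(A-B),\qquad\langle qu,u^2\rangle=\tfrac23B .
\]
Since $\xi=u^2-q(1+p)u$ and $p\eta=\frac13Uu-qu$, it follows that
\begin{align*}
\langle\phi,\xi\rangle&=\tfrac13|Uu|^2-\tfrac23\langle Uu,(1+p)u\rangle-\tfrac43B+3|qu|^2=\tfrac13|Uu|^2-A-B+3|qu|^2,\\
3|p\eta|^2&=\tfrac13|Uu|^2-2\langle Uu,qu\rangle+3|qu|^2=\tfrac13|Uu|^2-A-B+3|qu|^2 .
\end{align*}

\emph{Step 3. Sum of squares.} The operator $p_0=p-\frac12$ is skew-adjoint, so that $\langle p^3v,v\rangle=\frac18|v|^2-\frac32|p_0v|^2$. From \eqref{id1} and \eqref{id2},
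\begin{align*}
\langle\Psi,v\rangle&=3|p\eta|^2+4\mu\langle p\eta,p_0v\rangle+\tfrac32\mu^2|p_0v|^2+\tfrac\mu8(4-\mu)|v|^2\\
&=\tfrac13|p\eta|^2+\tfrac\mu8(4-\mu)|v|^2+\tfrac16|4p\eta+3\mu p_0v|^2 .
\end{align*}
In the original variables, this is \eqref{mono}. \hfill$\Box$

\subsection{Comparison with the soliton}

Translating $u$ to the right by $x_0$ multiplies $\cK_c(u)$, $\cJ_c(u)$ and $\|u\|_k^2$ by $e^{kx_0}$. Thus any $u\ne0$ has a unique translate such that $\|u\|_k=\|Q_c\|_k$. In the next lemma, $d$ is bounded but is not assumed to be small.

\begin{lemma}[Properties of $\cK_c$ and $\cJ_c$]\label{COMP}
Let $M>0$, let $J\subset(1,\infty)$ be compact, and let $c\in J$. Let $u\in H^1_k$ satisfy $\|u\|_{H^1}\le M$ and $\|u\|_k=\|Q_c\|_k$, and set $d=\|u-Q_c\|_k$. Then, with constants depending only on $M$ and $J$:
\begin{enumerate}
\item[\rm(i)] $|\cK_c(u)-2c(Q_c,u-Q_c)|\le Cd^2$, and $|D\cK_c(u)g-2c(Q_c,g)|\le Cd\,\|g\|_k$ for $g\in H^1_k$.
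\item[\rm(ii)] $\theta d^2\le\cJ_c(u)\le Cd$.
\item[\rm(iii)] If $u\in H^1_{k'}$ for some $k'>k$, and $m=1+\int|x|e^{kx}e(u)$, then
\[
-Cm\le(\partial_c\cK_c)(u)\le-\theta m+Cd .
\]
\end{enumerate}
\end{lemma}

Lemma \ref{COMP} is proved in Appendix A.

\section{Decomposition of the solution for large time}

\subsection{The induction scheme}

Let $u$ be an $H^1$ solution of \eqref{bbm}. We say that $(P_n)$ holds if, for $1\le j\le n$ and $t$ large, there exist $C^1$ functions $c_j(t)$, $X_j(t)$ such that, with
\[
r_n=u-\sum_{j=1}^nQ_{c_j(t)}(\cdot-X_j(t)),\qquad\omega_j=e^{-k(c_j(t))|x-X_j(t)|},
\]
the following properties are satisfied as $t\to+\infty$.
\begin{itemize}
\item $c_j(t)\to c_j^+$ and $\dot X_j(t)\to c_j^+$, where $c_j^+=\bc(r_{j-1})>1$.
\item $\|r_j(t)\|_{H^1(x>X_j(t)-L)}\to0$ for all $L>0$ and $1\le j\le n$.
\item $r_n$ solves \eqref{F} with $G=G_1+\dots+G_n$, and the function
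\[
h_n(t)=\sum_{j=1}^n\int\big(\omega_j^{-1}e(G_j)+\omega_j\,e(r_n)\big)dx
\]
is continuous, integrable, and tends to $0$.
\end{itemize}
Property $(P_0)$ is empty, with $r_0=u$, $h_0=0$, and $\bc(u)<\infty$ by \eqref{finite}. The second item implies $\bc(r_j)\le c_j^+$ and $X_{j-1}-X_j\to+\infty$. It also shows that $r_j(t,X_j+\cdot)\rightharpoonup0$, whence
\begin{equation}\label{split}
E(r_n(t))\to E(u)-\sum_{j=1}^nE(Q_{c_j^+}),\qquad H(r_n(t))\to H(u)-\sum_{j=1}^nH(Q_{c_j^+}).
\end{equation}

\begin{proposition}[Extraction of one soliton]\label{EXT}
If $(P_n)$ holds and $\bc(r_n)>1$, then $(P_{n+1})$ holds.
\end{proposition}

\noindent\emph{Proof of Proposition \ref{DEC} assuming Proposition \ref{EXT}.}
We iterate as long as $\bc(r_n)>1$, and call $N$ the number of steps. Then \eqref{dec} follows from $c_{n+1}^+=\bc(r_n)$. By \eqref{split}, $\sum_jE(Q_{c_j^+})\le E(u)$, so that $c_j^+\to1$ if $N=\infty$. \hfill$\Box$

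\subsection{Proof of Proposition \ref{EXT}}

Set $r=r_n$, $\bar c=\bc(r)$, $\sigma=\frac12(1+\bar c)$, $\nu=k(\sigma)$ and $\psi=\psi_\nu$. Since $s(k(\bar c))<\bar c$, we can fix $\delta>0$ and $k_1<1$ such that
\[
\sigma<\bar c-4\delta,\qquad s(k_1)<\bar c-4\delta,\qquad k(\bar c+2\delta)<k_1<\tfrac32k(\bar c-2\delta).
\]
Let $J=[\bar c-2\delta,\bar c+2\delta]$ and $h=h_n+e^{-\beta t}$, with $\beta$ small. For $t$ large, $c\in J$ and $X\in\R$, we claim
\begin{equation}\label{bump}
|r(t,X)|\ge\tfrac12Q_c(0)\quad\Longrightarrow\quad\sum_{j=1}^n\int\omega_j\,e(Q_c(\cdot-X))\le Ch(t).
\end{equation}
Indeed, if $c_j^+=\bar c$, then $k(c_j(t))\le\frac32k(c)$, and the $j$th term is at most $C\omega_j(t,X)\le C\int\omega_je(r)$, by the Sobolev inequality near $X$. If $c_j^+>\bar c$, this term is exponentially small, because $X\le(\bar c+o(1))t$.

\medskip
\noindent\emph{Step 1. Reduction to a function which decays on the right.}
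Let $\alpha>0$ be small, to be fixed in Step 3. Until then, the constants do not depend on $\alpha$. Take $T$ so large that on $[T,\infty)$, \eqref{bump} holds, $\dot X_j\ge\sigma$, $c_j(t)\ge\sigma$, and $\sup h+\int h\le\alpha^2$. Let $z$ solve \eqref{F} with the same $G$ as $r$, and with $z(T)=\chi r(T)$. Here $\chi$ is a cut-off function equal to $1$ near $+\infty$, supported so far to the right that $\|z(T)\|_{H^1}\le\alpha$.

Since $s(\nu)<\sigma$, as long as $z$ is small in $H^1$, Lemma \ref{FLUX} gives, for any $C^1$ curve $Y$ with $\dot Y\ge\sigma$,
\begin{equation}\label{monoz}
\frac d{dt}\int\psi(x-Y)e(z)+\theta\int e^{-\nu|x-Y|}e(z)\le2\int|e(z,G)| .
\end{equation}
We add these inequalities, for $Y=X_1,\dots,X_n$, to $\frac d{dt}E(z)=2(z,G)$, and we use
\[
\int|e(z,G_j)|\le h^{1/2}\Big(\int e^{-\nu|x-X_j|}e(z)\Big)^{1/2}.
\]
It follows that $\|z(t)\|_{H^1}\le C\alpha$ for all $t\ge T$, and that $\int_T^\infty\!\int|e(z,G)|\le C\alpha^2$. Then \eqref{monoz} gives, on any time interval where $\dot Y\ge\sigma$,
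\begin{equation}\label{smooth}
\iint e^{-\nu|x-Y|}e(z)\,dx\,dt\le C\alpha^2 .
\end{equation}
Using \eqref{monoz} on $[t_0,\infty)$ with $Y=\Lambda+\sigma t$, for $t_0$ and then $\Lambda$ large, we also get $\bc(z)\le\sigma$.

The function $w=r-z$ satisfies $\bc(w)=\bar c$ and
\[
\partial_tw=-\cD(w+w^2)+G_w,\qquad G_w=-2\cD(zw).
\]
This is a linear equation for $w$ with the bounded coefficient $1+w+2z$, and $w(T)$ vanishes near $+\infty$. Hence $w$ is $C^1$ in $H^1_k$ for all $k<1$. Since $\bc(w)>1$, we have $w(t)\ne0$ for all $t\ge T$.

\medskip
\noindent\emph{Step 2. The corrected functional.}
For $t\ge T$, $c\in J$ and $k=k(c)$, define $X=X(t,c)$ by $\|w(t)\|_k^2=e^{kX}\|Q_c\|_k^2$. In particular,
\begin{equation}\label{ahead}
\int_{x>X+L}e(w)\le Ce^{-kL}.
\end{equation}
With $Q=Q_c(\cdot-X)$, define the following functions of $(t,c)$:
\begin{align*}
&\kappa=e^{-kX}\cK_c(w)+2c(Q,z),&& d^2=\int e^{k(x-X)}e(w-Q),\\
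&m=1+\int|x-X|e^{k(x-X)}e(w),&&\rho^2=\int e^{-\nu|x-X|}e(z)+h .
\end{align*}
Then $X$ and $\kappa$ are $C^1$, $d\le C$ and $\rho\le C\alpha$. We claim
\begin{gather}
|\kappa-2c(Q,r-Q)|\le Cd^2,\qquad|\kappa|+|\partial_t\kappa|+|\partial_tX-c|\le C(d+\rho),\label{e1}\\
\partial_t\kappa+k(\partial_tX-c)\kappa\ge\theta d^2-C\rho^2,\label{e2}\\
|\partial_cX|\le Cm,\qquad-Cm\le\partial_c\kappa+k\kappa\,\partial_cX\le-\theta m+Cd .\label{e3}
\end{gather}
By translation, we may assume that $X=0$ at the point $(t,c)$ under consideration. The estimates on $\kappa$ itself follow from Lemma \ref{COMP} (i). Next, $\|G_w\|_k\le C|zw|_k\le C(\rho+\alpha d)$. Since $\Phi(Q)=c\,e(Q)$, \eqref{local} gives $|\partial_tX-c|\le C(d+\rho)$. By \eqref{mono} and Lemma \ref{COMP} (i),
\[
\partial_t\cK_c(w)-kc\,\cK_c(w)=\cJ_c(w)+D\cK_c(w)G_w=\cJ_c(w)+4c\int QQ'z+O(d\rho+\alpha d^2).
\]
By \eqref{defQ}, $c(Q',z)=\int(Q'+2QQ')z$, and therefore
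\[
\partial_t(Q,z)=-\partial_tX\,(Q',z)+\int Q'(z+z^2)+(Q,G)=-2\int QQ'z+(Q,G)+O(d\rho+\rho^2).
\]
The terms $\int QQ'z$ cancel in $\partial_t\kappa$, and we obtain
\[
\partial_t\kappa+k(\partial_tX-c)\kappa=\cJ_c(w)+2c(Q,G)+O(d\rho+\rho^2+\alpha d^2).
\]
If $d$ is below a small constant, \eqref{bump} applies, and $|(Q,G)|\le Ch$ by Cauchy--Schwarz. Otherwise, $|(Q,G)|\le Ch^{1/2}\le Cd\rho$. With Lemma \ref{COMP} (ii), this proves \eqref{e2} and completes \eqref{e1}. Finally, $|\partial_cX|\le Cm$ by the definition of $X$, and
\[
\partial_c\kappa+k\kappa\,\partial_cX=(\partial_c\cK_c)(w)+O(\alpha m).
\]
Thus \eqref{e3} follows from Lemma \ref{COMP} (iii).

\medskip
\noindent\emph{Step 3. Convergence of the front to a soliton.}

\emph{(i) There exists $t_0\ge T$ such that $\kappa(t_0,\bar c-\delta)>0$.}
Otherwise, for $c=\bar c-\delta$, set $Y=X+k^{-1}\log(\alpha-\kappa)$. By \eqref{e1}--\eqref{e2},
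\[
k(\alpha-\kappa)(\dot Y-c)=k\alpha(\dot X-c)-\big[\dot\kappa+k(\dot X-c)\kappa\big]\le C\alpha^2 .
\]
Hence $\dot Y\le c+C\alpha\le\bar c-\frac\delta2$. Since $Y-X$ is bounded, \eqref{ahead} contradicts $\bc(w)=\bar c$.

\smallskip
\emph{(ii) A curve along which $\kappa$ remains positive.}
Let $\gamma$ be a maximal solution, with values in the interior of $J$, of
\begin{equation}\label{ode}
\dot\gamma=\lambda(\bar c+2\delta-\gamma)\frac{d^2}m-A\rho^2,\qquad\gamma(t_0)=\bar c-\delta .
\end{equation}
In the rest of this step, all functions are evaluated at $(t,\gamma(t))$, and dots denote total derivatives. By \eqref{e2}--\eqref{e3},
\[
\dot\kappa+k(\dot X-\gamma)\kappa\ge(\theta-C\lambda)d^2-C\rho^2+A\rho^2(\theta m-Cd).
\]
We fix $\lambda>0$ small and $A$ large. Since $m\ge1$ and $\rho\le C\alpha$, for $\alpha$ small we get
\begin{equation}\label{along}
\dot\kappa+k(\dot X-\gamma)\kappa\ge\tfrac\theta2d^2+\rho^2m,\qquad|\dot X-\gamma|\le C(d+\rho+\rho^2m).
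\end{equation}
In particular, $\kappa$ remains positive. For $0<\epsilon<1$ and $C_0=1+\sup|\kappa|$, set
\[
Y=X+\frac1k\log\frac{\kappa+\epsilon}{C_0},\qquad\text{so that}\qquad
\dot Y-\gamma=\frac{\dot\kappa+k(\dot X-\gamma)(\kappa+\epsilon)}{k(\kappa+\epsilon)}-\frac{\dot k}{k^2}\log\frac{\kappa+\epsilon}{C_0}.
\]
For $\epsilon$ small, the numerator is at least $-C\epsilon^2$, by \eqref{along}. The logarithm is negative and $\dot k\ge-C\alpha^2$. Hence $\dot Y\ge\gamma-C\epsilon-C_\epsilon\alpha^2$. Fixing $\epsilon$ and then taking $\alpha$ small, we have
\[
\dot Y\ge\gamma-\delta\ge\bar c-3\delta>\sigma,\qquad|Y-X|\le C_\epsilon .
\]
By \eqref{smooth}, $A\int\rho^2dt\le C_\epsilon\alpha^2\le\frac\delta2$. Thus $\gamma\ge\bar c-\frac32\delta$, and by \eqref{ode}, $\gamma$ cannot reach $\bar c+2\delta$ in finite time. So $\gamma$ is global. It has bounded variation and converges to some $\gamma_\infty$.

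\smallskip
\emph{(iii) Tail estimate.}
By \eqref{ahead}, $|w|$ is small on $x>X+L$ for $L$ large. Using \eqref{flux} with $\omega=e^{k_1x}$, and $\|G_w\|_{k_1}\le C\alpha\|w\|_{k_1}$, we find for $\alpha$ small
\[
\frac d{dt}\|w\|_{k_1}^2\le k_1(\bar c-4\delta)\|w\|_{k_1}^2+Ce^{k_1Y}.
\]
We now fix $\alpha$, and allow the constants to depend on $w$. Since $\dot Y\ge\bar c-3\delta$, we obtain
\begin{equation}\label{tail}
\int e^{k_1(x-X)}e(w)\le C .
\end{equation}
Hence $m\le C$. By the definition of $X$, we also have $\int_{|x-X|<L}e(w)\ge\theta$ for some fixed $L$.

\smallskip
\emph{(iv) Conclusion.}
The last bound implies $\limsup X/t\le\bar c$, so that $\gamma_\infty\le\bar c+\delta$. Integrating \eqref{ode}, we get $\int^\infty d^2dt<\infty$. By \eqref{tail}, $d^2$ has a bounded derivative, and so $d\to0$. Also $\rho\to0$, since $\bc(z)\le\sigma$. Thus $\dot X\to\gamma_\infty$ and $\gamma_\infty\le\bar c$, while \eqref{ahead} gives $\gamma_\infty\ge\bar c$. Therefore $w(t,X+\cdot)\to Q_{\bar c}$ in $H^1_{\rm loc}$. By \eqref{tail}, the convergence holds in the norms $\|\cdot\|_{k(c)}$, uniformly for $c\in J$.

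\medskip
\noindent\emph{Step 4. Final choice of the parameters.}
By Step 3, uniformly for $c\in J$, $X(t,c)-X(t,\gamma(t))$ and $m(t,c)$ are bounded, $\rho(t,c)\le C\rho(t,\gamma(t))$, and $d+|\kappa|\le C|c-\bar c|+o(1)$. Then \eqref{e3} gives $-C\le\partial_c\kappa\le-\theta/2$ for $c$ near $\bar c$ and $t$ large. Hence there is a $C^1$ function $c(t)\to\bar c$ such that $\kappa(t,c(t))=0$. From now on, all functions are evaluated at $(t,c(t))$. Setting $r'=r-Q$, we deduce from \eqref{e1}--\eqref{e3}
\begin{equation}\label{mod}
\dot c\ge\theta d^2-C\rho^2,\qquad|\dot c|+|\dot X-c|\le C(d+\rho),\qquad|(Q,r')|\le Cd^2 .
\end{equation}
In particular, $d^2+\rho^2$ is integrable, and it tends to $0$. The function $r'=(w-Q)+z$ solves \eqref{F} with forcing term $G+G'$, where
\[
G'=-2\cD(Qr')+(\dot X-c)Q'-\dot c\,(\partial_cQ_c)(\cdot-X).
\]
Let $\omega=e^{-k|x-X|}$. Since $Q\le C\omega$, Lemma \ref{FLUX} and \eqref{mod} give
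\begin{equation}\label{newG}
\int\omega\,e(r')+\int\omega^{-1}e(G')\le C(d^2+\rho^2).
\end{equation}
For $j\le n$, \eqref{bump} gives $\int\omega_je(r')\le Ch$. Finally, $\|r'\|_{H^1(x>X-L)}\to0$, since $d\to0$ and $\bc(z)\le\sigma$. Thus $(P_{n+1})$ holds with $c_{n+1}=c$, $X_{n+1}=X$, $G_{n+1}=G'$, and $h_{n+1}\le C(d^2+\rho^2)$. \hfill$\Box$

\subsection{Exponential convergence}

\begin{proposition}[Rate of convergence]\label{RATE}
Assume that $u(0)\in H^1_a$ for some $a\in(0,1)$, that $N<\infty$, and that the $c_j^+$ are distinct. Then there exist $x_j^+\in\R$ such that, for $t$ large,
\[
h_N(t)+\sum_{j=1}^N\big(|c_j(t)-c_j^+|+|X_j(t)-c_j^+t-x_j^+|\big)\le Ce^{-\beta t}.
\]
\end{proposition}

\noindent\emph{Proof.}
Let $n<N$ and assume that $h_n\le Ce^{-\beta t}$. We keep the notation of Step 4. By \eqref{mod} and induction, it suffices to prove that $d^2+\rho^2\le Ce^{-\beta t}$.

For $b>0$ small, $z(T)\in H^1_b$ and $\|G\|_b^2\le Ce^{bX_1}h_n\le Ce^{-\beta t}$. By Lemma \ref{FLUX},
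\[
\frac d{dt}\|z\|_b^2\le b\sigma\|z\|_b^2+2\|z\|_b\|G\|_b,
\]
so that $\|z\|_b^2\le Ce^{b\sigma t}$. As $X/t\to\bar c>\sigma$, we get $\rho^2+\int_{x>X}e(z)\le Ce^{-\beta t}$.

For $L$ large, set $\varphi=\psi(x-X+L)$ and
\[
\cV=2(Q,r')+\int\varphi\,e(r')=E(r)-E(Q_c)-\int(1-\varphi)e(r'),\qquad\cW=d^2+\int\varphi_x\,e(r').
\]
By \eqref{local},
\[
\dot\cV=-\dot c\,\frac d{dc}E(Q_c)+\int\varphi_x\big(\Phi(r')-\dot Xe(r')\big)-2\int(1-\varphi)e(r',G')+O(e^{-\beta t}).
\]
Since the speeds are distinct, $\bc(r')<\bar c$, and thus $\int\varphi_x|r'|^3\le o(1)\cW+C_Le^{-\beta t}$. By \eqref{mod} and \eqref{flux}, the sum of the first two terms is at most $-\theta\cW+C_Le^{-\beta t}$, with $\theta$ independent of $L$. Considering separately $x-X>-L/2$ and $x-X<-L/2$, and using $k(\bar c)>\nu$, we see that $(1-\varphi)^2\omega\le Ce^{-\theta L}(\omega+\varphi_x)$. By \eqref{newG} and Cauchy--Schwarz, the third term is at most $Ce^{-\theta L}(\cW+\rho^2)$. Fixing $L$ large, we obtain
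\[
\dot\cV\le-\theta\cW+Ce^{-\beta t}.
\]
Moreover, $|\cV|\le C\cW+Ce^{-\beta t}$. Indeed, we use \eqref{mod} for $(Q,r')$, the bound $\varphi\le C_L\varphi_x$ for $x<X$, and $r'=(w-Q)+z$ for $x>X$. Since $\cW\to0$, integration gives
\[
\int_t^\infty\cW\le C\cW(t)+Ce^{-\beta t}.
\]
Hence $\int_t^\infty\cW$ decays exponentially. So does $\cW$, which has a bounded derivative. \hfill$\Box$

\section{Volume of a solution without solitons}

We now use Proposition \ref{MONO} with $c\to1$. The forcing term below accounts for the solitons which have already been removed.

\begin{proposition}[Sign of the remaining volume]\label{SIGN}
Let $a\in(0,1)$, and let $r\in C^1([0,\infty),H^1_a)$ be a solution of \eqref{F} with $G=-\cD f$. Assume that $r$ is bounded in $H^1$, that $r(0)\in L^1$, and that
\[
\bc(r)=1,\qquad\|r(t)\|_a\le Ce^{Ct},\qquad\int(1+e^{ax})(|f|+f^2)\,dx\le Ce^{-\beta t}.
\]
Then
\begin{equation}\label{sign}
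\int r(0)+\limsup_{\ell\to0^+}\ \ell\int_0^{1/\ell}\!\!\int e^{\ell(x-t)}r^2\,dx\,dt\le0 .
\end{equation}
\end{proposition}

\noindent\emph{Proof.}
Let $k>0$ be small and $c=1/(1-k^2)$. In this proof, \emph{the constants do not depend on $k$}. Let $U=\int_x^{+\infty}r$, and define $\eta$ and $V$ from $r$ as in \eqref{etaV}. By H\"older's inequality, $\|r(t)\|_k\le Ce^{Ckt}$.

\smallskip
\emph{Step 1. Uniform bound on the dissipation.}
Let $K(t)=e^{-kct}\cK_c(r(t))$. We use \eqref{DK} with $g=G$ and $\Gamma=\cR f$. The first two estimates in \eqref{hardy} give
\[
|D\cK_c(r)G|\le C\|r\|_k^2\|f\|_{L^1}+C\|r\|_k|f|_k\le Ce^{-\beta t}.
\]
Since $|U(0,x)|\le C\min(1,e^{-ax/2})$, we have $|K(0)|\le C$. By Claim \ref{AHEAD}, $K(t)\to0$ as $t\to+\infty$. Integrating \eqref{mono} in time, we get
\begin{equation}\label{diss}
k\int_0^\infty\!\!\int e^{k(x-ct)}(\eta_x^2+V^2)\,dx\,dt\le C .
\end{equation}

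\emph{Step 2. Two estimates on $U$.}
We have $\partial_tU+c\,\partial_xU=V+\cR f$ and $k|U(0)|_k^2\le C$. By \eqref{diss} and Cauchy--Schwarz in time,
\begin{equation}\label{U2}
k\int e^{k(x-ct)}U^2dx\le C(1+t).
\end{equation}
Next, let $W_k=(U-6ck)_+$. Where $W_k>0$, we have $\eta\ge-\partial_xW_k+\frac1{6c}W_k^2$. Multiplying by $e^{kx}W_k^2$ and integrating, we get
\[
\frac k3\int e^{kx}W_k^3+\frac1{6c}|W_k^2|_k^2\le|\eta|_k\,|W_k^2|_k .
\]
Thus $|W_k^2|_k\le6c|\eta|_k\le\frac{12c}k|\eta_x|_k$, and by \eqref{diss},
\begin{equation}\label{W4}
\int_0^\infty\!\!\int e^{k(x-ct)}W_k^4\,dx\,dt\le Ck^{-3}.
\end{equation}

\emph{Step 3. The weighted volume becomes small.}
Let $\ell>0$ be small. We use Step 2 with $k=\ell$ and with $k=16\ell$. For these values and $t\le\ell^{-3}$, $e^{k(x-ct)}$ is comparable to $e^{ky}$, where $y=x-t$. By \eqref{U2}--\eqref{W4}, there is a time $t_\ell\in[\frac12\ell^{-3},\ell^{-3}]$ at which
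\[
\int e^{\ell y}W_\ell^4+\int e^{16\ell y}W_{16\ell}^4\le C,\qquad\ell\int e^{16\ell y}U^2\le C\ell^{-3}.
\]
We have $U_+\le W_\ell+C\ell$ and $U_+\le W_{16\ell}+C\ell^{3/4}|U|^{1/4}$. At time $t_\ell$, H\"older's inequality gives
\begin{align*}
\ell\int_{y<0}e^{\ell y}U_+&\le\Big(\ell\int e^{\ell y}W_\ell^4\Big)^{1/4}+C\ell,\\
\ell\int_{y>0}e^{\ell y}U_+&\le C\Big(\ell\int e^{16\ell y}W_{16\ell}^4\Big)^{1/4}+C\ell^{3/4}\Big(\ell\int e^{16\ell y}U^2\Big)^{1/8}.
\end{align*}
Therefore, with $c=1/(1-\ell^2)$, the function
\[
I_\ell(t)=\int e^{\ell(x-ct)}r\,dx=\ell\int e^{\ell(x-ct)}U\,dx
\]
satisfies $I_\ell(t_\ell)\le C\ell^{1/4}$.

\smallskip
\emph{Step 4. The weighted volume is almost increasing.}
Since $\int e^{\ell x}\cD g=-\ell c\int e^{\ell x}g$, we have
\[
\dot I_\ell=\ell c\int e^{\ell(x-ct)}(r^2+f)\,dx\ge\ell\int e^{\ell(x-ct)}r^2dx-C\ell e^{-\beta t}.
\]
We integrate on $[0,t_\ell]$ and let $\ell\to0$. By dominated convergence, $I_\ell(0)\to\int r(0)$, and \eqref{sign} follows. \hfill$\Box$

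\section{Proofs of the main results}

\subsection{Volume of the outgoing solitons. Proof of Theorem \ref{VOL}}

After decreasing $a$, we have $u_0\in H^1_a$ with $a<1$.

\smallskip
\emph{Proof of (ii).} The convergence of $X_j-c_j^+t$ is given by Proposition \ref{RATE}. For $t\ge0$, set
\[
R_j=Q_{c_j^+}(x-c_j^+t-x_j^+),\qquad r=u-\sum_jR_j,\qquad f=2r\sum_jR_j+2\sum_{i<j}R_iR_j .
\]
Then $r$ solves \eqref{F} with $G=-\cD f$, $\bc(r)=1$, and $\|r(t)\|_a\le Ce^{Ct}$ for $a$ small, by \eqref{finite}. By Proposition \ref{RATE}, and since the speeds are distinct, $\int(|f|+f^2)\le Ce^{-\beta t}$. Moreover, $|f|\le C\sum_jR_j$, so that $\int e^{ax}(|f|+f^2)\le Ce^{Ct}$ for $a$ small. By H\"older's inequality, the assumptions of Proposition \ref{SIGN} hold for a smaller $a$. Thus $\int r(0)\le0$, which is \eqref{trace}.

\smallskip
\emph{Proof of (i).} Assume that $u_0\ne0$ and $N=0$. We first check that $\|u(t)\|_{L^2}\ge\theta$ for all $t$. If $H(u_0)\ne0$, this follows from $|H(u)|\le C\|u\|_{L^2}^2$. If $H(u_0)=0$, then $\|u(t)\|_{L^\infty}\ge\frac32$, and we use $\|u\|_{L^\infty}^2\le\|u\|_{L^2}E(u)^{1/2}$.

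By \eqref{finite}, $\int_{|x|<Ct}u^2\ge\theta$ for $t$ large. Hence the upper limit in \eqref{sign}, for $r=u$ and $f=0$, is positive. Therefore $\int u_0<0$. \hfill$\Box$

\subsection{Outcome of the collision. Proof of Theorem \ref{COL}}

\noindent\emph{Step 1. Decay of the ingoing solution.}
Let $R_j=Q_{c_j^-}(x-c_j^-t-x_j^-)$ and $\varepsilon=u-R_1-R_2$. Then $\varepsilon$ solves \eqref{F} with $G=-\cD f$, where $f=2\varepsilon(R_1+R_2)+2R_1R_2$.

By \eqref{ingoing}, there is $\beta>0$ such that $\|\varepsilon\|_{H^1}^2+\int e^{a|x|}f^2\le Ce^{2\beta t}$ for $t\le0$ and all small $a>0$. For $\Lambda>1$, let $P=\int\min(e^{a|x|},\Lambda)e(\varepsilon)$. By Lemma \ref{FLUX}, $\dot P\le CaP+Ce^{\beta t}P^{1/2}$, uniformly in $\Lambda$. Fixing $a$ small, integrating from $-\infty$ and letting $\Lambda\to\infty$, we get $\int e^{a|x|}e(\varepsilon)\le Ce^{2\beta t}$. Hence $u(0)$ satisfies the assumptions of Theorem \ref{VOL}. Moreover, $\|\varepsilon(t)\|_{L^1}\to0$ as $t\to-\infty$, so that
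\begin{equation}\label{Iin}
I(u)=I(Q_{c_1^-})+I(Q_{c_2^-}).
\end{equation}

Next, let $k_2=k(c_2^-)$, and fix $\nu<1$ such that $k_2<\nu<2k_2$ and $s(\nu)<c_2^-$. For $t\le0$, $e^{\nu(x-c_2^-t)/2}R_2$ is bounded and $e^{\nu(x-c_2^-t)/2}R_1$ is exponentially small. Thus $\int e^{\nu(x-c_2^-t)}f^2\le Ce^{2\beta t}$. Now let $P=e^{\nu\Lambda}\int\psi_\nu(x-c_2^-t-\Lambda)e(\varepsilon)$. For $-t$ large, $\varepsilon$ is small, and \eqref{flux} gives $\dot P\le Ce^{\beta t}P^{1/2}$, uniformly in $\Lambda$. As before, $\int e^{\nu(x-c_2^-t)}e(\varepsilon)\le Ce^{2\beta t}$. Therefore $u(t)\in H^1_\nu$ for all $t$, and
\begin{equation}\label{past}
\lim_{t\to-\infty}\|u(t,\cdot+c_2^-t+x_2^-)-Q_{c_2^-}\|_{k_2}=0 .
\end{equation}

\noindent\emph{Step 2. Proof that $N\ge1$ and $c_1^+>c_2^-$.}
By \eqref{past} and Lemma \ref{COMP} (i), $e^{-k_2c_2^-t}\cK_{c_2^-}(u(t))\to0$ as $t\to-\infty$. Since $E(u)>E(Q_{c_2^-})$, $u(t)$ is never a translate of $Q_{c_2^-}$. By Proposition \ref{MONO} and Lemma \ref{COMP} (ii), this function of $t$ is strictly increasing, and so $\cK_{c_2^-}(u(0))>0$.

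As $u(0)\in H^1_\nu$, we still have $\cK_c(u(0))>0$ for some $c>c_2^-$ with $k=k(c)<\nu$. By Proposition \ref{MONO},
\[
Ce^{-kct}\|u(t)\|_k^2\ge e^{-kct}\cK_c(u(t))\ge\cK_c(u(0))>0\qquad\text{for }t\ge0 .
\]
By Claim \ref{AHEAD}, $c_1^+=\bc(u)\ge c>c_2^-$.

\medskip
\noindent\emph{Step 3. The fast soliton.}
Set $E_j^\pm=E(Q_{c_j^\pm})$ and $E_0=E(u)=E_1^-+E_2^-$. We use the strictly convex function $\cH$ and the strictly concave function $\cI$ of Claim \ref{QID}. Since $H(r_n)\le\cH(E(r_n))$, \eqref{split} gives, for every finite $n\le N$,
\begin{equation}\label{maj}
\sum_{j\le n}E_j^+\le E_0,\qquad\cH(E_1^-)+\cH(E_2^-)\le\sum_{j\le n}\cH(E_j^+)+\cH\Big(E_0-\sum_{j\le n}E_j^+\Big).
\end{equation}
The function $\tau\mapsto\cH(\tau)+\cH(E_0-\tau)$ is strictly convex and takes the same value at $E_2^-$ and at $E_1^-$. Thus \eqref{maj} with $n=1$ excludes $E_2^-<E_1^+<E_1^-$. By Step 2, we conclude that
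\begin{equation}\label{order}
E_1^+\ge E_1^-,\qquad\sum_{j\ge2}E_j^+\le E_2^- .
\end{equation}

\noindent\emph{Step 4. The slow soliton and the third soliton.}
Assume first that $N\le2$, and set $E_2^+=0$ if $N=1$. By \eqref{order}, the outgoing speeds are distinct. Using \eqref{Iin}, Theorem \ref{VOL} (ii), and the properties of $\cI$, we have
\[
\cI(E_1^-)+\cI(E_2^-)\le\cI(E_1^+)+\cI(E_2^+)\le\cI(E_1^+)+\cI(E_0-E_1^+)\le\cI(E_1^-)+\cI(E_2^-).
\]
Hence equality holds throughout, which forces $E_1^+=E_1^-$ and $E_2^+=E_2^-$. Thus $N=2$, and $E(r_2(t))\to0$ by \eqref{split}. With Proposition \ref{RATE}, this is case (a).

Assume now that $N\ge3$. By \eqref{order}, $0<E_2^+<E_2^-$. If $E_1^+=E_1^-$, then \eqref{maj} with $n=2$ reads $\cH(E_2^-)\le\cH(E_2^+)+\cH(E_2^--E_2^+)$. This is impossible, since $\cH$ is strictly convex and $\cH(0)=0$. Hence $E_1^+>E_1^-$, and this is case (b). \hfill$\Box$

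\appendix

\section{Appendix -- Proof of Lemma \ref{COMP}}

\noindent\emph{Proof of (i).}
In the scaled variables of the proof of Proposition \ref{MONO}, the soliton is $Q=-U_Q'$, where $U_Q=6/(1+e^x)$. For this function, $\eta=\xi=0$ and $(e^xU_Q)'=Q$. Since $e^xqf=(e^xf)'$, \eqref{id1} gives $e^x\Psi=2(1-\mu\partial_x^2)Q'$. In the original variables, this means
\begin{equation}\label{grad}
D\cK_c(Q_c)g=2c\,(Q_c,g).
\end{equation}
Taking $g=Q_c'$, we find $\cK_c(Q_c)=0$.

Let $\varepsilon=u-Q_c$ and $W=\int_x^{+\infty}\varepsilon$. By \eqref{hardy} and $\|\varepsilon\|_{H^1}\le C$, the functions $W$, $W^2$, $W\varepsilon$ and $\varepsilon^2$ are all $O(d)$ in the norm $|\cdot|_k$. Since $Q_c$ and its primitive are bounded, the second estimate of (i) follows from \eqref{DK}. The same bound holds along the segment from $Q_c$ to $u$, and the first estimate follows by integration.

\medskip
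\noindent\emph{Proof of (ii).}
The upper bound follows from \eqref{mono}, (i), and $\|\cD(u+u^2)-cQ_c'\|_k\le Cd$.

For the lower bound, we use the scaled variables, in which the weight is $e^x$ and
\[
U'=-U+\tfrac16U^2-\eta .
\]
Let $\alpha^2=\int e^xe(\eta)$. By \eqref{hardy}, $\alpha^2\le C\cJ_c(u)$. Since $d\le C$, it suffices to prove that $d\le C\alpha$ when $\alpha$ is small.

\smallskip
\emph{Step 1. For $\alpha$ small, $U(x_0)=3$ for some $|x_0|\le C$.}
Otherwise, there is a sequence $u_n$ with $\alpha_n\to0$ and $U_n\ne3$ on $[-n,n]$. Since $|U_n|\le Ce^{-x/2}$, a subsequence of $U_n$ converges, uniformly on each half-line $[-L,\infty)$, to a global solution of $U'=-U+\frac16U^2$ which vanishes at $+\infty$. Such a solution is either $0$ or a translate of $U_Q$. The translates of $U_Q$ cross the value $3$, so the limit is $0$.

Therefore $g_n=\frac16U_n^2-\eta_n$ satisfies $\int_{-L}^\infty e^xe(g_n)\to0$. From
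\[
U_n(x)=e^{-(x+L)}U_n(-L)+\int_{-L}^xe^{-(x-x')}g_n(x')\,dx'
\]
and Young's inequality, $\int_{-L}^\infty e^xU_n^2\to0$. Since $u_n=U_n-g_n$, we get $\int_{-L}^\infty e^xe(u_n)\to0$. As $\int_{-\infty}^{-L}e^xe(u_n)\le Ce^{-L}$, this contradicts the normalization of $u_n$ for $L$ large.

\smallskip
\emph{Step 2. Linear estimate.}
We translate $x_0$ to $0$, which changes the weighted norms by bounded factors. Then $W=U-U_Q$ satisfies
\begin{equation}\label{eqW}
W(0)=0,\quad W'=\frac{Q'}QW+\frac{W^2}6-\eta,\qquad\text{i.e.}\quad W(x)=\int_0^x\frac{Q(x)}{Q(x')}\Big(\frac{W^2}6-\eta\Big)(x')\,dx' .
\end{equation}
For $x'$ between $0$ and $x$, we have $e^{(x-x')/2}Q(x)/Q(x')\le4e^{-|x-x'|/2}$. Let $\Omega$ be the largest interval containing $0$ on which $|W|<\frac1{10}$. By Young's inequality, $e^{x/2}W$ is $O(\alpha)$ in $L^2(\Omega)$, and then in $L^\infty(\Omega)$. For $\alpha$ small, it follows that $\Omega=(-L,\infty)$, with $L\le\infty$ and $e^{-L}\le C\alpha^2$.

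Since $u-Q=-W'$, \eqref{eqW} gives $\int_\Omega e^xe(u-Q)\le C\alpha^2$. Outside $\Omega$, the same integral is at most $Ce^{-L}\le C\alpha^2$. Thus, before translation, $\int e^xe(u-Q(\cdot-x_0))\le C\alpha^2$. The normalization of $u$ now gives $|x_0|\le C\alpha$, and so $d\le C\alpha$.

\medskip
\noindent\emph{Proof of (iii).}
Differentiating $\cK_c(Q_c)=0$ and using \eqref{grad}, we have
\[
(\partial_c\cK_c)(Q_c)=-c\,\frac d{dc}E(Q_c)\le-2\theta_0<0 .
\]
Write $\cK_c(u)=\int e^{kx}F$, so that $(\partial_c\cK_c)(u)=\int e^{kx}(k'(c)xF+\partial_cF)$, where $k'(c)>0$. We have $|U|+|u|\le Ce^{-kx/2}$ for $x>0$, and $|U|\le C(1+|x|^{1/2})$ for $x<0$. This gives $|(\partial_c\cK_c)(u)|\le Cm$.

For the upper bound, we split the integral into three parts, for $L$ large.
\begin{itemize}
\item The part $x<-L$ tends to $0$ as $L\to\infty$, uniformly in $u$.
\item For $x>L$, $F\le C|U|^3-\frac14e(u)$ and $|\partial_cF|\le C(|U|^3+e(u))$. So this part is at most $CLe^{-kL/2}-\theta\int_L^\infty xe^{kx}e(u)$.
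\item The part $|x|<L$ differs from the same integral for $Q_c$ by at most $C_Ld$.
\end{itemize}
Fixing $L$, we get $(\partial_c\cK_c)(u)\le-\theta_0-\theta\int_L^\infty xe^{kx}e(u)+Cd$. Since $m\le C_L+\int_L^\infty xe^{kx}e(u)$, the result follows. \hfill$\Box$

\section{Appendix -- Identities related to $Q_c$}

\begin{claim}\label{QID}
The map $c\mapsto E(Q_c)$ is an increasing bijection from $(1,\infty)$ onto $(0,\infty)$, with positive derivative. Define $\cI$ and $\cH$ on $[0,\infty)$ by
\[
\cI(E(Q_c))=I(Q_c),\qquad\cH(E(Q_c))=H(Q_c),\qquad\cI(0)=\cH(0)=0 .
\]
Both are continuous, $\cI$ is increasing and strictly concave, and $\cH$ is strictly convex. Moreover, $H(v)\le\cH(E(v))$ for all $v\in H^1$.
\end{claim}

\noindent\emph{Proof.}
From \eqref{defQ}, $I(Q_c)=6\sqrt{c(c-1)}$ and $E(Q_c)=\frac65c^{-1/2}(c-1)^{3/2}(6c-1)$. Hence
\[
\frac d{dc}E(Q_c)=\frac{3\sqrt{c-1}}{5c^{3/2}}(24c^2-8c-1),\qquad\frac1{\cI'(E(Q_c))}=\frac{c-1}{5c}\Big(12c+2+\frac1{2c-1}\Big).
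\]
The last expression is positive and increasing for $c>1$. By the equation of $Q_c$, $\cH'(E(Q_c))=c/2$, which is increasing.

The sharp inequality of Sz.-Nagy \cite{Na} reads $\int|v|^3\le C_*(\int v^2)^{5/4}(\int v_x^2)^{1/4}$, with equality for $v=A\cosh^{-2}(\lambda x)$. Therefore the supremum of $H$ on $\{E=E_0\}$ is the maximum of $\frac\tau2+\frac{C_*}3\tau^{5/4}(E_0-\tau)^{1/4}$ over $[0,E_0]$. This maximum is reached at an interior point, so the supremum is attained by a function $v$ of the above form with $A>0$. It solves $v+v^2=c(v-v'')$ for some Lagrange multiplier $c$. Integrating this equation gives $c>1$, and thus $v=Q_c$. \hfill$\Box$

\end{document}
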